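\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\newenvironment{subproof}{\begin{proof}\renewcommand{\qedsymbol}{$\triangleleft$}}{\end{proof}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\FF}{\mathcal F}\newcommand{\JJ}{\mathcal J}\newcommand{\BB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Leb}{Leb}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Cov}{Cov}

\begin{document}
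\title[Khintchine's theorem for almost every dynamical system]{Khintchine's theorem for all positive entropy measures of almost every dynamical system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every $C^r$ self-map of the $d$-torus, $r>1$, every ergodic measure of positive entropy is strongly extremal and obeys Khintchine's dichotomy for all monotone approximating functions. Here ``almost every'' is meant in the sense of prevalence. More generally, given any Lebesgue nullset, almost every map has no such measure charging the set. Each almost-everywhere theorem about Lebesgue measure therefore passes to all of these measures at once. We assume no hyperbolicity, conformality, Gibbs property or lower bound on dimension.

For a prescribed $C^{1+\alpha}$ system the same holds in almost every smooth system of coordinates. A single typical choice of coordinates serves for all real-analytic maps, and for all Gibbs measures of finite analytic iterated function systems. The proof shows that an invariant measure can carry only a finite amount of information per unit time about a random perturbation, even after summing over all scales.
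\end{abstract}
\maketitle

\section{Introduction}

A basic aim of metric Diophantine approximation is to decide which singular measures share the approximation properties of Lebesgue measure. This paper is about the measures left invariant by smooth maps.

Fix $D\in\N$ and let $\T^D=\R^D/\Z^D$. Write $\|y\|$ for the distance from $y\in\T^D$ to $0$ in the max norm. For $\psi:\N\to[0,\infty)$ let
\[
W(\psi)=\{y\in\T^D:\|qy\|<\psi(q)\text{ for infinitely many }q\in\N\}.
\]
We call a probability measure $\mu$ on $\T^D$ a \emph{Khintchine measure} if, for every nonincreasing $\psi$,
\[
\mu(W(\psi))=\begin{cases}0&\text{if }\sum_q\psi(q)^D<\infty,\\ 1&\text{if }\sum_q\psi(q)^D=\infty.\end{cases}
\]
Khintchine's theorem says that Lebesgue measure has this property. A much weaker property is \emph{extremality}, which asks only that $\mu(W(\psi))=0$ for $\psi(q)=q^{-1/D-\varepsilon}$, $\varepsilon>0$. A measure is \emph{strongly extremal} if, for every $\varepsilon>0$ and almost every $y$, the inequality $\prod_i\|qy_i\|<q^{-1-\varepsilon}$ has only finitely many solutions.

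Strong extremality was proved for nondegenerate manifolds by Kleinbock and Margulis \cite{KM}, and for friendly measures by Kleinbock, Lindenstrauss and Weiss \cite{KLW}. Das, Fishman, Simmons and Urba\'nski \cite{DFSU1,DFSU2} extended it to weakly quasi-decaying measures. They put forward the thesis that nearly all measures arising in dynamics and fractal geometry are quasi-decaying, and hence extremal. For general diffeomorphisms in dimension $d$, their results cover hyperbolic measures of dimension greater than $d-1$. Measures of smaller dimension are left as a question in \cite{DFSU2}.

Khintchine's dichotomy for fractal measures, asked for in \cite{KLW}, has proved much harder. After work of Khalil and Luethi \cite{KL}, it was established for irreducible self-similar measures by B\'enard, He and Zhang \cite{BHZ1,BHZ2}. Shao \cite{Shao} extended it to nonsingular $C^{1+\alpha}$ images of these, and Zhang \cite{Zhang} treated products of self-similar measures on the line. These arguments use exact self-similarity. A chaotic map has uncountably many ergodic measures, and in general they have neither self-similarity nor any rate of mixing.

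No theorem can cover all systems. The Gauss map is analytic near the Cantor set of numbers with partial quotients in $\{1,2\}$, and has positive entropy there, yet all these numbers are badly approximable. A hyperbolic set inside a rational hyperplane carries no extremal measure at all. We show that such examples are exceptional. For \emph{almost every} system, \emph{all} ergodic measures of positive entropy are Khintchine measures, and they satisfy any other almost-everywhere theorem that is named in advance.

\begin{convention}
$A\lesssim B$ means $A\le CB$ for a constant $C$, and $A\asymp B$ means $A\lesssim B\lesssim A$. Tori carry the max metric, and $|\cdot|$ is the Euclidean norm. Measures on $\R^D$ are reduced modulo $\Z^D$. Shannon entropy is denoted by $H$. Proofs of claims end with $\triangleleft$.
\end{convention}

\begin{convention}
A property holds for \emph{almost every} $C^r$ map if there is a random $C^\infty$ map $\xi$ such that, for \emph{every} $C^r$ map $T_0$, the property holds almost surely for $T_0+\xi$. This is prevalence in the sense of \cite{Christensen,HSY}.\footnote{The proofs enclose the exceptional sets in projections of Borel sets, and these are universally measurable.} Our $\xi$ is the explicit Gaussian series of \S\ref{ssprobe}.
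\end{convention}

\subsection{Almost every dynamical system}

\begin{definition}
Let $Z\subset\T^D$ be a Lebesgue nullset. A measure $\mu$ is \emph{$Z$-typical} if it is a Khintchine measure and $\mu(Z)=0$.
\end{definition}

\begin{theorem}[Proven in Section \ref{secreduction}]\label{thmsystem}
Fix $d\in\N$, $1<r\le\infty$, and a Lebesgue nullset $Z\subset\T^d$. For almost every $T\in C^r(\T^d,\T^d)$, every ergodic $T$-invariant measure of positive entropy is $Z$-typical.

Moreover, for almost every $T$ the same is true of $T+S$, simultaneously for all real-analytic maps $S:\T^d\to\R^d$.
\end{theorem}

Diffeomorphisms form an open subset of $C^r(\T^d,\T^d)$, so the theorem applies to almost every diffeomorphism. The last assertion says that the exceptional systems have infinite codimension in a strong sense: through almost every map passes an infinite-dimensional affine space containing none of them.

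Taking $Z$ to be a countable union of classical exceptional sets gives the following.

\begin{corollary}
For almost every $T\in C^r(\T^d,\T^d)$, every ergodic measure $\mu$ of positive entropy is strongly extremal, and $\mu$-a.e.\ point is normal in every base. Given countably many approximating functions in advance, we may also require $\mu$-a.e.\ point to obey, for each of them, every applicable theorem on Lebesgue-a.e.\ point. Examples are Gallagher's multiplicative theorem \cite{Gallagher}, Schmidt's counting formula \cite{Schmidt}, and the Duffin--Schaeffer theorem \cite{KoMa,PV}.
\end{corollary}

Theorem \ref{thmsystem} also has a purely dynamical consequence. Choose a positive entropy ergodic measure of $T_0+\xi$ as a measurable function of $\xi$, in any way whatever. Then the average of the chosen measures is absolutely continuous.

\subsection{Every system, in almost all coordinates}
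Let $M$ be a real-analytic manifold. A \emph{system} on $M$ is a map from an open subset of $M$ into $M$. Its invariant measures are assumed to have compact support in its domain.

\begin{theorem}[Proven in Section \ref{secreduction}]\label{thmobservable}
Fix $D\in\N$, $1<r\le\infty$, a Lebesgue nullset $Z\subset\T^D$, and a system $f_0$ on $M$ of class $C^{1+\alpha}$, $\alpha>0$. Almost every $\Phi\in C^r(M,\R^D)$ has the following property. If $\mu$ is an ergodic measure of positive entropy for $f_0$, or for any real-analytic system on $M$, then $\Phi_*\mu$ is $Z$-typical.
\end{theorem}

When $D=\dim M$ and $\Phi$ is a chart, $\Phi_*\mu$ is just $\mu$ read in new coordinates. Thus the conclusion of Theorem \ref{thmsystem} also holds typically within each smooth conjugacy class. Since $D$ is arbitrary, embeddings into higher dimensions and into spaces of matrices are covered as well.

By an \emph{analytic iterated function system} we mean finitely many maps $(f_a)_{a\in A}$, real-analytic near a compact set $K\subset\R^k$, with $f_a(K)\subset K$ and
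\[
c|x-x'|\le|f_a(x)-f_a(x')|\le c'|x-x'|\qquad(x,x'\in K)
\]
for some $0<c\le c'<1$. We require the limit set to contain more than one point. A \emph{Gibbs measure} is the image, under the coding map, of the invariant Gibbs state of a H\"older potential on $A^\N$. Overlaps and nonconformal maps are allowed.

\begin{theorem}[Proven in Section \ref{secreduction}]\label{thmIFS}
Fix $D,r,Z$ as above. For almost every $\Phi\in C^r(\R^k,\R^D)$, the measure $\Phi_*\mu$ is $Z$-typical for every Gibbs measure $\mu$ of every analytic iterated function system on $\R^k$.
\end{theorem}

\subsection{Scope, and comparison with other work}
These theorems say nothing about a prescribed measure in prescribed coordinates. In particular they do not contain the results of \cite{DFSU1} or \cite{BHZ2}. For one fixed measure and one fixed nullset, the statement $\Phi_*\mu(Z)=0$ follows from Fubini's theorem. The difficulty is that $\mu$ is chosen after the perturbation is known, from an infinite-dimensional family, and could be tailored to $Z$ at every scale. The closest precedent that we know for this order of quantifiers is the work of B\'ar\'any, Simon and \'Spiewak \cite{BSS}. They prove dimension formulas that hold, for almost every parameter, for all ergodic measures simultaneously. Dimension estimates do not detect arbitrary nullsets, such as those of full dimension that occur in Khintchine's theorem.

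Some hypothesis on $\mu$ is needed in the second part of Theorem \ref{thmsystem}, since a constant $S$ can make $0$ a fixed point. We use positive entropy only to exclude very close returns (Theorem \ref{thmorbits}). We do not know whether it can be dropped from the first part.

\subsection{The idea of the proof}
The perturbation is a sum of independent terms $\xi_m$ whose amplitudes $\rho_m$ decrease rapidly. Suppose an orbit is visible at precision $\rho_m$ for $n_m$ steps. If it were unrelated to the next terms of the perturbation, those terms would randomize the next block of digits of all its points independently. Any bias in these digits must therefore be paid for by mutual information between the orbit and the perturbation. Because the orbit is stationary, the information per unit time at the different scales forms a telescoping series. The total bias over all scales is then finite, whereas concentrating on a nullset needs infinite bias.

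Two ingredients are known in other settings. Bounding the bias of a selection by mutual information, also across several scales, is a method from learning theory \cite{XR,AAV}. The error terms in the telescoping series are controlled by counting small singular values of the linearized orbit equations. This is the mechanism of Luo and Yang's proof of the Downarowicz--Newhouse conjecture on symbolic extensions \cite{LY}, see also \cite{DNbound}, and it resembles the Craig--Simon bound for the density of states \cite{CS}. We prove both ingredients in the form we need.

\medskip\noindent\textbf{Outline of the paper.}
Section \ref{secreduction} reduces the three theorems to one statement about stationary orbits, Theorem \ref{thmorbits}. Section \ref{secdioph} derives that statement from a bound on the total bias, Proposition \ref{propbias}. Section \ref{secbias} proves the bound.

\section{Proof of Theorems \ref{thmsystem}, \ref{thmobservable} and \ref{thmIFS} (positive entropy $\Rightarrow$ slow recurrence $\Rightarrow$ typicality)}\label{secreduction}

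\subsection{The random perturbation}\label{ssprobe}
Fix $\alpha\in(0,1]$ such that all the given maps are of class $C^{1+\alpha}$. Put $\lambda=1+\alpha/8$ and $\theta=\alpha/32$, and for $m\ge1$ let
\[
t_m=\lceil\lambda^m\rceil,\qquad \rho_m=2^{-t_m},\qquad \ell_m=2^{-m^3},\qquad n_m=2^{m^2}.
\]
We will use the following facts without comment.
\begin{itemize}
\item $\lambda^4<1+\alpha$ and $\rho_{m+1}\asymp\rho_m^\lambda$. In particular $\rho_{m+1}/\rho_m\lesssim\rho_m^{4\theta}$.
\item Each of $t_m$, $n_m$ and $1/\ell_m$ is $\rho_m^{-o(1)}$.
\item $n_m$ grows faster than any power of $t_m$, and $1/\ell_m$ grows faster than any power of $n_m$.
\end{itemize}

Fix $k,D\in\N$. Let $\varphi$ be a smooth function supported in $(-1,1)^k$ with $\sum_{p\in\Z^k}\varphi(\cdot-p)^2=1$. Let $g=(g_{m,p})$, for $m\ge1$ and $p\in\ell_m\Z^k/\Z^k$, be independent standard Gaussian vectors in $\R^D$, and let $\gamma$ be the law of $g$. Define maps $\T^k\to\R^D$ by
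\[
\xi_m(x)=\rho_m\sum_p\varphi\Big(\frac{x-p}{\ell_m}\Big)g_{m,p},\qquad \xi=\sum_{m\ge1}\xi_m .
\]
The vector $\xi_m(x)$ has covariance $\rho_m^2I$. It is independent of the values of $\xi_m$ at distance $\ge2\ell_m$ from $x$. Let
\[
\Omega_R=\{g:|g_{m,p}|\le Rt_m\text{ for all }m,p\}.
\]
By Borel--Cantelli, $\gamma(\bigcup_R\Omega_R)=1$. On $\Omega_R$ we have
\begin{equation}\label{eqnorms}
\|\xi_m\|_{C^j}\le C_{j,R}\,t_m\rho_m\ell_m^{-j}\qquad(j\ge0).
\end{equation}
Hence $\xi$ is almost surely $C^\infty$.

\subsection{Slowly recurrent orbits}
Let $d\ge\max(k,D)$. Let $\pi:\T^d\to\T^k$ be the projection onto some $k$ of the coordinates. Let $V\subset\R^d$ be the span of the last $D$ coordinates, and regard $\xi$ as $V$-valued. For $z_i\in\T^d$, we denote by $y_i\in\T^D$ its last $D$ coordinates.

\begin{definition}
A family $\FF$ of maps $\T^d\to\T^d$ is \emph{small} if the following hold.
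\begin{itemize}
\item[(i)] $\FF$ is bounded in $C^{1+\alpha}$.
\item[(ii)] $F'(z)V\subset V$ for all $F\in\FF$ and $z\in\T^d$.
\item[(iii)] For some $C$ and all $t\ge2$, $\FF$ can be covered by $\exp(t^C)$ balls of radius $2^{-t}$ in the $C^1$ metric.
\end{itemize}
The $C^1$ closure of a small family is small, so we may always take $\FF$ compact in $C^1$.
\end{definition}

\begin{definition}
A sequence $(z_i)_{i\in\Z}$ in $\T^d$ is \emph{$R$-separated at $i$} if
\[
\dist(\pi z_j,\pi z_i)\ge R^{-1}|j-i|^{-R}\qquad\text{for all }j\ne i.
\]
It is \emph{slowly recurrent} if it is $R$-separated at $0$ for some $R\ge 1$.
\end{definition}

\begin{theorem}[Proven in Section \ref{secdioph}]\label{thmorbits}
Fix a small family $\FF$ and a Lebesgue nullset $Z\subset\T^D$. For $\gamma$-a.e.\ $g$ the following holds. Let $F\in\FF$, and let $(z_i)_{i\in\Z}$ be a stationary random orbit of $T=F+\xi\circ\pi$ that is almost surely slowly recurrent. Then the law of $y_0$ is $Z$-typical.
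\end{theorem}

The link with entropy is a standard consequence of the Ornstein--Weiss return time theorem \cite{OW,STV}. We need both directions of time, so we include a proof, using the argument of \cite{Kontoyiannis}.

\begin{lemma}\label{lemrecurrence}
Let $f:\T^k\to\T^k$ be Lipschitz and let $\mu$ be an ergodic measure of positive entropy. Let $(x_i)_{i\in\Z}$ be the stationary orbit given by the natural extension of $\mu$. Almost surely there is $R$ such that $\dist(x_j,x_0)\ge R^{-1}|j|^{-R}$ for all $j\neq0$.
\end{lemma}

\begin{proof}
Translate the dyadic grids by a uniformly random vector. For each grid, the expected $\mu$-measure of the $2^{-i}$-neighborhood of its boundary is $O(2^{-i})$. So we can fix a translation for which these measures are summable in $i$, for every grid. Choose a grid fine enough that its entropy $h$ under $f$ is positive, and let $a_i$ be the cube containing $x_i$. By Borel--Cantelli, there is almost surely $c>0$ such that $x_i$ is at distance $\ge c2^{-i}$ from the boundary of $a_i$ for all $i\ge0$. Let $\Lambda\ge1$ be a Lipschitz constant for $f$. If $\dist(x_j,x_0)<c(2\Lambda)^{-n}$, then
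\begin{equation}\label{eqreturn}
a_{j+i}=a_i\qquad(0\le i<n).
\end{equation}

By the chain rule and Birkhoff's theorem, almost surely for large $n$, the word $a_0\dots a_{n-1}$ has conditional probability at most $e^{-hn/2}$ given $(a_i)_{i<0}$. Given $(a_i)_{i<0}$, each $j<0$ allows at most one word satisfying \eqref{eqreturn}. So the probability that the word is this unlikely and satisfies \eqref{eqreturn} for some $-e^{hn/4}\le j<0$ is at most $e^{-hn/4}$. For $j>0$ the same argument applies after conditioning on $(a_i)_{i\ge n}$, since $H(a_0\mid a_1,a_2,\dots)=h$ as well.

By Borel--Cantelli, almost surely for large $n$ we have $\dist(x_j,x_0)\ge c(2\Lambda)^{-n}$ whenever $0<|j|\le e^{hn/4}$. This implies the lemma.
\end{proof}

\subsection{Deduction of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmsystem}]
Take $d=k=D$ and $\pi=\mathrm{id}$, and fix $T_0$. For $j\in\N$, let $\FF_j$ consist of the maps $T_0+S$ whose Fourier coefficients satisfy $|\widehat S(p)|\le je^{-|p|/j}$. To determine $S$ within $2^{-t}$ in $C^1$, it suffices to know $O(t^d)$ coefficients to $O(t)$ binary digits. So $\FF_j$ is small. Every real-analytic $S$ occurs for some $j$. Now apply Theorem \ref{thmorbits} to each $\FF_j$, together with Lemma \ref{lemrecurrence}.
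\end{proof}

\begin{proof}[Proof of Theorem \ref{thmobservable}]
Embed $M$ analytically in an open cube $(0,1)^k\subset\T^k$, and let $P$ be an analytic retraction of a neighborhood of $M$ onto $M$. Fix $\Phi_0$. We prove the assertion for $\Phi=\Phi_0+\xi|_M$.

Let $f$ be a system with invariant measure $\mu$. Take $d=k+D$, $z=(x,y)$ and $\pi z=x$, and put
\[
F(x,y)=\big(\chi(x)f(Px),\ \chi(x)\Phi_0(Px)\big).
\]
Here $\chi$ is a smooth cutoff, equal to $1$ near the support of $\mu$ and supported where these maps are defined. We can choose $\chi$ from a fixed countable set. Note that $F'V=0$.

For $f=f_0$ this gives countably many maps $F$. Now fix $\chi$ and $j\in\N$. Consider the analytic $f$ for which $f\circ P$ extends holomorphically, with bound $j$, to the complex $1/j$-neighborhood of the support of $\chi$. Such a map is determined there within $2^{-t}$ in $C^1$ by $O(t^k)$ Taylor coefficients, each known to $O(t)$ digits. So the corresponding maps $F$ form a small family. Countably many small families therefore account for all pairs $(f,\mu)$ in the theorem.

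If $(x_i)$ is the natural extension of $\mu$, then $z_i=(x_i,\Phi(x_{i-1}))$ is a stationary orbit of $F+\xi\circ\pi$. It is slowly recurrent by Lemma \ref{lemrecurrence}, and $y_0$ has law $\Phi_*\mu$. Theorem \ref{thmorbits} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIFS}]
Let $(a_i)_{i\in\Z}$ be the stationary sequence for which $(a_{-1},a_{-2},\dots)$ has the given Gibbs law. Let $x_i$ be the point coded by $(a_{i-1},a_{i-2},\dots)$. Then $x_{i+1}=f_{a_i}(x_i)$, and $x_0$ has law $\mu$. We use the Gibbs property in the form $\P[ww']\asymp\P[w]\P[w']$ for cylinders.

The limit set $\Lambda$ has two points, so there are words $w_1,w_2$ of equal length with $f_{w_1}\Lambda$ and $f_{w_2}\Lambda$ disjoint. A ball of radius $\varepsilon$ then misses one of $f_{ww_1}\Lambda$ and $f_{ww_2}\Lambda$, for every word $w$ of length at most a small constant times $\log(1/\varepsilon)$. Given $w$, each of $w_1,w_2$ follows with probability bounded below. Hence $\mu(B(x,\varepsilon))\lesssim\varepsilon^\beta$ for some $\beta>0$, uniformly in $x$.

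For $j>0$, the point $x_j$ is within $O((c')^j)$ of a function of $a_0,\dots,a_{j-1}$. The joint law of these symbols and $x_0$ is at most a constant times the product of their laws. So
\[
\P(|x_{-j}-x_0|\le j^{-R})=\P(|x_j-x_0|\le j^{-R})\lesssim j^{-R\beta},
\]
which is summable for large $R$. Also $x_j=x_0$ with $j\ne0$ has probability zero, because it forces a point with nonatomic law to be the fixed point of some $f_w$. Thus $(x_i)$ is almost surely slowly recurrent.

Identify $\R^k$ analytically with $(0,1)^k$. Identify $A$ with the odd digits in base $N=2\#A+1$, and put $u_i=\sum_{j\ge0}a_{i+j}N^{-j-1}\in\T$. Choose smooth functions $\chi_a$ with disjoint supports and $\chi_a=1$ on $[a/N,(a+1)/N]$. With $\chi$ a cutoff as before, let
\[
F(u,x,y)=\Big(Nu,\ \sum_a\chi_a(u)\chi(x)f_a(x),\ \chi(x)\Phi_0(x)\Big),\qquad\pi(u,x,y)=x.
\]
These maps again fall into countably many small families. Apply Theorem \ref{thmorbits} to $z_i=(u_i,x_i,\Phi(x_{i-1}))$.
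\end{proof}

\section{Diophantine properties of slowly recurrent orbits}\label{secdioph}

\subsection{Finite total bias}
We treat the perturbation, the map, the orbit and the approximating function as jointly random, and allow them to be strongly dependent.

\begin{definition}\label{defadmissible}
An \emph{admissible process} consists of random variables $g$, $F\in\FF$, $(s_m)_{m\ge1}$ and $(z_i,b_i)_{i\in\Z}$, with $b_i\in\{0,1\}$, such that for some constant $R$:
\begin{itemize}
\item[(A1)] The law of $g$ is at most $R\gamma$, and $g\in\Omega_R$.
\item[(A2)] $(z_i)$ is an orbit of $T=F+\xi\circ\pi$. The joint law of all the variables is unchanged when $(z_i,b_i)$ is shifted and the others are kept fixed.
\item[(A3)] If $b_i=1$, then the orbit is $R$-separated at $i-1$ and at $i$.
\item[(A4)] $s_m$ takes values in a set of cardinality at most $\exp(Rt_m^R)$.
\end{itemize}
\end{definition}

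Translate all dyadic grids of $\T^d$ by one vector. The half-open cubes of side $\rho_m$ in the translated grid, and their projections to $\T^D$, will be called \emph{cubes of level $m$}. Write $s_{\le m}=(s_1,\dots,s_m)$. A \emph{test function of type $(m,J)$} is a function $\Theta(s_{\le m},y)>0$ which, for each value of $s_{\le m}$, is constant on the cubes of level $m+J$ in $\T^D$ and has average at most $1$ on each cube of level $m$.

\begin{proposition}[Proven in Section \ref{secbias}]\label{propbias}
For every admissible process there are a translation of the grids, an integer $m_0$, and a summable sequence $c_m\ge0$ such that
\begin{equation}\label{eqbias}
\E\big[b_0\log\Theta(s_{\le m},y_0)\big]\le c_m+\dots+c_{m+J-1}
\end{equation}
for all $m\ge m_0$, all $J\ge1$, and all test functions $\Theta$ of type $(m,J)$.
\end{proposition}

\subsection{Proof of Theorem \ref{thmorbits} assuming Proposition \ref{propbias}}
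Enlarge $Z$ to a Borel nullset. If the conclusion fails for $g$, then there are $R\in\N$, $F\in\FF$, a nonincreasing $\psi$, and a shift-invariant law $\nu$ on orbits of $F+\xi\circ\pi$, with the following property. With positive $\nu$-probability, the orbit is $R$-separated at $-1$ and at $0$, and $y_0\in Y$. Here one of three cases holds:
\begin{itemize}
\item[(a)] $Y=Z$;
\item[(b)] $\sum\psi(q)^D\le R$ and $Y=W(\psi)$;
\item[(c)] $\sum\psi(q)^D=\infty$ and $Y=\{y:\|qy\|\ge\psi(q)\text{ for all }q\ge R\}$.
\end{itemize}

Fix $R$ and the case. The quadruples $(g,F,\psi,\nu)$ with these properties and with $g\in\Omega_R$ form a Borel subset of a Polish space. Its projection $\Omega'$ to the first factor is analytic, hence $\gamma$-measurable. It suffices to show that $\gamma(\Omega')=0$.

Suppose not. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris}, we can choose $(F,\psi,\nu)$ as a $\gamma$-measurable function of $g\in\Omega'$. Sample $g$ from $\gamma$ conditioned on $\Omega'$, and then sample $(z_i)$ from $\nu$. Put $b_i=1$ if the orbit is $R$-separated at $i-1$ and at $i$ and $y_i\in Y$. Put $b_i=0$ otherwise. Then (A1)--(A3) hold with a larger constant, and
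\[
\P(b_0=1)>0.
\]
In each case we choose $s_m$ and derive a contradiction.

\medskip\noindent\textbf{Case (a).}
Let $s_m$ be constant. Given $\delta>0$, choose an open set $U\supset Z$ with $\Leb(U)\le\delta\rho_{m_0}^D$. Let $u_m(y)$ be $\delta$ plus the density of $U$ in the cube of level $m$ containing $y$. Then $u_{m_0}\le2\delta$, and $u_{m_0+J}/u_{m_0}$ is a test function of type $(m_0,J)$. If $b_0=1$, then $y_0\in U$, so $u_{m_0+J}(y_0)\to1+\delta$ as $J\to\infty$. By \eqref{eqbias} and bounded convergence,
\[
\P(b_0=1)\log\frac1{2\delta}\le\sum_mc_m .
\]
This is false for small $\delta$.

\medskip
For the other two cases, fix a large integer $K$ depending only on $D$, and an integer $J$ with $\lambda^{J-1}>7D$. Put
\[
\beta_j=K^{j/D}\psi(K^j),\qquad \JJ_m=\{j:\rho_m^{-2D}\le K^j<\rho_{m+1}^{-2D}\}.
\]
By condensation, $\sum\beta_j^D$ and $\sum\psi(q)^D$ converge or diverge together. For large $m$ and $j\in\JJ_m$ we have $j\asymp t_m$ and $\rho_{m+J}\le K^{-3j}$.

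In each case we will round $\beta_j$ to a number $\varepsilon_j$ with $O(1+\log j)$ possible values, and put
\[
s_m=(\varepsilon_j)_{j\in\JJ_m},\qquad p_m=\sum_{j\in\JJ_m}\varepsilon_j^D .
\]
Then (A4) holds. From now on $m$ is large.

\medskip\noindent\textbf{Case (b).}
Let $\varepsilon_j$ be the least power of $2$ that is $\ge\max(\beta_j,j^{-2})$. Then $\sum_j\varepsilon_j^D$ is bounded by a constant. Consider the balls
\[
B\big(p/q,\ \varepsilon_jK^{-j/D}/q\big)\qquad(j\in\JJ_m,\quad K^j\le q<K^{j+1},\quad p\in\Z^D).
\]
Let $E_m$ be the union of the cubes of level $m+J$ that meet one of them. Every point of $W(\psi)$ lies in infinitely many $E_m$.

The radii are at least $K^{-3j}$, so $E_m$ lies in the union of the doubled balls. Since $q\rho_m\ge1$, a cube of level $m$ meets $O((q\rho_m)^D)$ doubled balls with denominator $q$. Hence $E_m$ has density at most $Ap_m$ in each cube of level $m$, for a constant $A$. It follows that $\exp(\one_{E_m}-2Ap_m)$ is a test function of type $(m,J)$. By \eqref{eqbias},
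\[
\P(b_0=1,\ y_0\in E_m)\le c_m+\dots+c_{m+J-1}+2A\,\E p_m .
\]
The right side is summable. But $b_0=1$ implies $y_0\in E_m$ for infinitely many $m$, which contradicts the Borel--Cantelli lemma.

\medskip\noindent\textbf{Case (c).}
If $\min(\beta_j,1)\ge j^{-2}$, let $\varepsilon_j$ be the largest power of $2$ that is $\le\min(\beta_j,1)$. Otherwise let $\varepsilon_j=0$. Then $\sum\varepsilon_j^D=\infty$, so the numbers $\bar p_m=\min(p_m,1)$ satisfy $\sum\bar p_m=\infty$. The following is a localized form of the usual ubiquity argument \cite{BDV}.

\begin{claim}\label{claimubiquity}
There is a union $E_m$ of cubes of level $m+J$, determined by $s_m$, which has density at least $a\bar p_m$ in each cube of level $m$, for a constant $a>0$. Every $y\in E_m$ satisfies $\|qy\|<\psi(q)$ for some $q\ge\rho_m^{-2D}/K$.
\end{claim}

\begin{subproof}
Let $C$ be a cube of level $m$, and let $C'$ be the concentric cube of half the side. Fix $j\in\JJ_m$ with $\varepsilon_j\ne0$, and write
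\[
Q=K^j,\qquad\delta_j=KQ^{-1-1/D},\qquad\varrho_j=\varepsilon_jQ^{-1-1/D}.
\]
By Dirichlet's theorem, every $y$ satisfies $\|qy\|\le Q^{-1/D}$ for some $1\le q\le Q$. The points of $C'$ for which one can take $q\le Q/K$ have measure at most
\[
\sum_{q\le Q/K}(q\rho_m+3)^D\,\frac{2^D}{q^DQ}\le\frac{4^D\rho_m^D}{K}+\frac{12^D(1+\log Q)}{Q}.
\]
Since $Q\ge\rho_m^{-2D}$, this is at most $\Leb(C')/2$ when $K$ and $m$ are large. So half of $C'$ lies within $\delta_j$ of rational points $p/q$ with $Q/K<q\le Q$.

Among those rational points that are within $\delta_j$ of $C'$, choose a maximal $\delta_j$-separated set. Its cardinality is $\asymp(\rho_m/\delta_j)^D$. Let $A_j\subset C$ be the union of the open balls of radius $\varrho_j/2$ about its points. These balls are disjoint, so $\Leb(A_j)\asymp\varepsilon_j^D\Leb(C)$.

Let $j<j'$. Monotonicity of $\psi$ gives $\varrho_{j'}\le2K^{j-j'}\varrho_j$. Each ball of $A_j$ meets $O(1+(\varrho_j/\delta_{j'})^D)$ balls of $A_{j'}$. Therefore
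\[
\Leb(A_j\cap A_{j'})\lesssim\big(K^{j-j'}+\varepsilon_{j'}^D\big)\Leb(A_j).
\]
By Cauchy--Schwarz, if $p_m>0$ then $\bigcup_jA_j$ has density $\gtrsim p_m^2/(p_m+p_m^2)\gtrsim\bar p_m$ in $C$.

Let $E_m$ be the union, over all $C$, of the cubes of level $m+J$ that meet some $A_j$. Since $\rho_{m+J}\le\varrho_j/2$, a point $y\in E_m$ is at distance less than $\varrho_j$ from one of the chosen points $p/q$. Then $\|qy\|<\varepsilon_jQ^{-1/D}\le\psi(Q)\le\psi(q)$.
\end{subproof}

Since $1-1/e>1/2$, the function $\exp(a\bar p_m/2-\one_{E_m})$ is a test function of type $(m,J)$. For large $m$, $b_0=1$ implies $y_0\notin E_m$. So \eqref{eqbias} gives
\[
\tfrac a2\,\E[b_0\bar p_m]\le c_m+\dots+c_{m+J-1}.
\]
The right side is summable. This contradicts $\sum\bar p_m=\infty$ and $\P(b_0=1)>0$, and completes the proof of Theorem \ref{thmorbits}.\qed

\section{Proof of Proposition \ref{propbias}}\label{secbias}

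Fix an admissible process. Implied constants, and the meaning of ``large $m$'', may depend on the process but not on the test function. By (A1) and \eqref{eqnorms}, the map $T$ is bounded in $C^{1+\alpha}$ by a constant.

\subsection{Two lemmas}
Define the linearized orbit operator $L_n:(\R^d)^n\to(\R^d)^{n-1}$ by
\[
(L_nu)_i=u_{i+1}-T'(z_i)u_i\qquad(0\le i\le n-2).
\]
It is surjective. Let $N_n(\varepsilon)$ be the number of its $d(n-1)$ singular values that are $\le\varepsilon$. By the min-max principle, $d+N_n(\varepsilon)$ is the largest dimension of a subspace on which $|L_nu|\le\varepsilon|u|$.

\begin{lemma}[Cf.\ \cite{LY,CS}]\label{lemsingular}
We have $\displaystyle\sum_m\frac{t_m}{n_m}\,\E N_{n_m}(2\rho_m^\theta)<\infty$.
\end{lemma}

\begin{proof}
The columns of $L_n$ belonging to $u_1,\dots,u_{n-1}$ form a unipotent matrix. By the Cauchy--Binet formula, the product of the singular values $\sigma$ of $L_n$ is therefore at least $1$. They are bounded above by a constant, so
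\[
\sum_\sigma\log^+(1/\sigma)\lesssim n.
\]
Choose $m_1$ with $2\rho_m^\theta\le\rho_m^{\theta/2}$ for $m\ge m_1$. For such $m$, the inequality $\sigma\le2\rho_m^\theta$ forces $t_m\lesssim\log^+(1/\sigma)$. Since $t_m$ grows geometrically,
\begin{equation}\label{eqsumsing}
\sum_{m\ge m_1}t_mN_n(2\rho_m^\theta)\lesssim n\qquad\text{for every }n.
\end{equation}

Next split a window of length $ln$ into $l$ windows of length $n$. In each, take a subspace of maximal dimension on which the corresponding operator has norm $\le\varepsilon$. On the direct sum of these subspaces, impose the $d(l-1)$ equations $(L_{ln}u)_i=0$ at the junctions. On the resulting subspace, $|L_{ln}u|\le\varepsilon|u|$. Counting dimensions and using (A2), we get $\E N_{ln}(\varepsilon)\ge l\,\E N_n(\varepsilon)$.

Since $n_m$ divides $n_{m_2}$ for $m\le m_2$, the sum in the lemma over $m_1\le m\le m_2$ is at most $1/n$ times the expectation of the left side of \eqref{eqsumsing}, with $n=n_{m_2}$. This is bounded independently of $m_2$.
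\end{proof}

Let $g_{\le m}$ denote the coefficients $g_{j,p}$ with $j\le m$.

\begin{lemma}[Cf.\ \cite{XR}]\label{leminfo}
Let $X$ be a random variable with finitely many values. Let $g'=g_{\le m}$, and let $g''$ consist of the coefficients $g_{j,p}$ with $m<j\le m+3$. Let $\Psi\ge0$ be measurable with $\log\Psi(X,g',g'')$ bounded, and suppose that
\[
\int\Psi(x,g',g'')\,d\gamma(g'')\le2\qquad\text{for all }x,g'.
\]
Then $\E\log\Psi(X,g',g'')\le H(X\mid g')-H(X\mid g',g'')+\log(2R)$.
\end{lemma}

\begin{proof}
Let $p(x\mid g')$ and $p(x\mid g',g'')$ be the conditional laws of $X$. By (A1),
\[
\E\left[\Psi(X,g',g'')\frac{p(X\mid g')}{p(X\mid g',g'')}\right]
\le\E\sum_xp(x\mid g')\Psi(x,g',g'')\le2R .
\]
Now apply Jensen's inequality to the logarithm.
\end{proof}

\subsection{Predicting the orbit at a finer scale}
Put $\varepsilon_m=\rho_m^\theta\rho_{m+3}$. Suppose the grids are translated by a uniformly random vector. The probability that $z_0$ is within $\varepsilon_m$ of the boundary of its cube of level $m+3$ then has mean at most $2d\rho_m^\theta$. By Markov's inequality and Borel--Cantelli, we can fix a translation for which this probability is at most $\rho_m^{\theta/2}$ for all large $m$.

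For each $m$, choose $F_m$ from a finite subset of $\FF$ of cardinality $\exp(t_m^{O(1)})$, as a Borel function of $F$, so that $F_m$ is within $\rho_m^2$ of $F$ in $C^1$. By (A4), the variable $\sigma_m=(F_m,s_{\le m+2})$ takes at most $\exp(t_m^{C_0})$ values, for a constant $C_0\ge1$ and large $m$. Let $Q_m(z)$ be the cube of level $m$ containing $z$, and put
\[
X_m^n=\big(\sigma_m,\ (b_i,Q_m(z_i))_{0\le i<n}\big),\qquad X_m=X_m^{n_m}.
\]

Now fix a large $m$, and write $n=n_m$ and $z=(z_0,\dots,z_{n-1})$. Let $\hat z_i$ be the center of $Q_m(z_i)$. Write $z_i=\hat z_i+v_i$ with $v_i\in\R^d$ and $|v_i|\le\sqrt d\rho_m$. Define
\[
\hat T=F_m+\sum_{j\le m}\xi_j\circ\pi,\qquad(\hat Lu)_i=u_{i+1}-\hat T'(\hat z_i)u_i\quad(0\le i\le n-2).
\]
Let $w_i$ be the representative of $\hat T(\hat z_i)-\hat z_{i+1}$ in $[-\frac12,\frac12)^d$, and let
\[
\eta_i=\sum_{j=m+1}^{m+3}\xi_j(\pi\hat z_i).
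\]
Thus $\hat z$, $\hat L$ and $w$ are functions of $(X_m,g_{\le m})$. For fixed $X_m$, the vector $\eta$ is a linear function of the coefficients of levels $m+1$, $m+2$ and $m+3$.

Expanding the equation $z_{i+1}=T(z_i)$ gives
\begin{equation}\label{eqlinear}
(\hat Lv)_i=w_i+\eta_i+O(t_m\rho_{m+4}).
\end{equation}
Indeed, the Taylor remainder of $\hat T$ is $O(\rho_m^{1+\alpha})$, and replacing $F$ by $F_m$ costs $O(\rho_m^2)$. By \eqref{eqnorms}, evaluating $\xi_{m+1},\xi_{m+2},\xi_{m+3}$ at $\pi\hat z_i$ instead of $\pi z_i$ costs $O(\rho_m^2)$, and the later $\xi_j$ contribute $O(t_m\rho_{m+4})$. The last of these errors dominates, because $\lambda^4<1+\alpha$. All terms other than $w_i$ are small, so the congruence modulo $\Z^d$ is an equality.

Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $\hat L^*\hat L$ with eigenvalue $\le\rho_m^{2\theta}$. Let $B=(\hat L^*\hat L)^{-1}(I-\Pi)\hat L^*$, where the inverse is taken on the range of $I-\Pi$. Then
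\[
B\hat L=I-\Pi,\qquad\|B\|\le\rho_m^{-\theta}.
\]
Both $\Pi$ and $B$ are functions of $(X_m,g_{\le m})$. Applying $B$ to \eqref{eqlinear}, and using $\rho_{m+4}\lesssim\rho_m^{4\theta}\rho_{m+3}$, we get for large $m$
\begin{equation}\label{eqpredict}
|v-\Pi v-B(w+\eta)|\le\varepsilon_m/2 .
\end{equation}
Also $|\Pi v|\le1$.

We have $\|\hat L-L_n\|\lesssim\rho_m^\alpha$, so $\rk\Pi\le d+N_n(2\rho_m^\theta)$ for large $m$. By Lemma \ref{lemsingular}, the sequence
\[
e_m=\frac{t_m^{C_0}+t_m\,\E\rk\Pi}{n_m}
\]
is therefore summable.

Let $\BB$ be the event that some $z_i$ with $0\le i<n$ is within $\varepsilon_m$ of the boundary of $Q_{m+3}(z_i)$. By stationarity $\P(\BB)\le n\rho_m^{\theta/2}$, so
\begin{equation}\label{eqbad}
nt_m\P(\BB)\le1 .
\end{equation}
By \eqref{eqpredict}, outside $\BB$ the following holds.
\begin{itemize}
\item[($*$)] If $u$ is in the range of $\Pi$ and $|u-\Pi v|\le\varepsilon_m/2$, then each of the $n$ points of $\hat z+B(w+\eta)+u$ lies in the same cube of level $m+3$ as the corresponding point of $z$.
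\end{itemize}

\subsection{The information is summable}
Let
\[
I_m=H(X_m\mid g_{\le m})-H(X_m\mid g_{\le m+3})\ge0 .
\]
This is the information that the coarse orbit carries about the next three terms of the perturbation.

\begin{claim}\label{claimsum}
$\sum_mI_m/n_m<\infty$.
\end{claim}

\begin{subproof}
We first show that, with $n=n_m$,
\begin{equation}\label{eqrefine}
H(X_{m+3}^n\mid X_m,g_{\le m+3})\lesssim n e_m .
\end{equation}
The conditioning determines $\hat z,w,\eta,B,\Pi$ and the $b_i$. Specifying $\sigma_{m+3}$ and whether $\BB$ occurs costs entropy $O(t_m^{C_0})$. The unit ball of the range of $\Pi$ has an $\varepsilon_m/2$-net with at most $(5/\varepsilon_m)^{\rk\Pi}$ points. So by ($*$), outside $\BB$ there are at most that many possibilities for the cubes $(Q_{m+3}(z_i))_{0\le i<n}$. On $\BB$ there are at most $\rho_{m+3}^{-dn}$ possibilities. Taking expected logarithms and using \eqref{eqbad} proves \eqref{eqrefine}.

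Put $h_m=H(X_m\mid g_{\le m})/n_m$. The variable $X_{m+3}$ is made up of $n_{m+3}/n$ shifted copies of $X_{m+3}^n$. By (A2), each copy has the same joint law with $g$. Subadditivity of entropy and \eqref{eqrefine} give
\[
nh_{m+3}\le H(X_{m+3}^n\mid g_{\le m+3})\le H(X_m\mid g_{\le m+3})+O(ne_m)=nh_m-I_m+O(ne_m).
\]
Thus $I_m/n_m\le h_m-h_{m+3}+O(e_m)$. The $h_m$ are finite and nonnegative, and $\sum e_m<\infty$. Summing over $m$ proves the claim.
\end{subproof}

\subsection{Bias costs information}

\begin{claim}\label{claimbias}
For large $m$, every test function $\Theta\ge1/2$ of type $(m+2,1)$ satisfies
\[
\E\big[b_0\log\Theta(s_{\le m+2},y_0)\big]\le I_m/n_m+O(e_m).
\]
\end{claim}

\begin{subproof}
Since $\Theta$ is a test function, $\Theta\le\rho_{m+3}^{-D}$, so $|\log\Theta|\lesssim t_m$. For $z'\in(\T^d)^n$ put
\[
G(z')=\prod_{0\le i<n,\ b_i=1}\Theta(s_{\le m+2},y'_i).
\]
The function $G$ is determined by $X_m$. By (A2),
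\begin{equation}\label{eqstationary}
\E\log G(z)=n\,\E\big[b_0\log\Theta(s_{\le m+2},y_0)\big].
\end{equation}
Let $\gamma_\Pi$ be the standard Gaussian measure on the range of $\Pi$. With $g',g''$ as in Lemma \ref{leminfo}, define
\[
\Psi(X_m,g',g'')=\int G\big(\hat z+B(w+\eta)+u\big)\,d\gamma_\Pi(u).
\]
We compare $\Psi$ with $G(z)$, and then check the hypothesis of Lemma \ref{leminfo}.

\emph{Step 1: lower bound.} The ball of radius $\varepsilon_m/2$ about $\Pi v$ contains a cube of side $\varepsilon_m/\sqrt{\rk\Pi}$, and it lies within distance $2$ of the origin. Since $\rk\Pi\le dn$, its $\gamma_\Pi$-measure is at least $\exp(-O(t_m\rk\Pi))$. So by ($*$), outside $\BB$ we have
\[
\log G(z)\le\log\Psi+O(t_m\rk\Pi).
\]
On $\BB$, both logarithms are $O(nt_m)$. Using \eqref{eqbad}, we get
\begin{equation}\label{eqlower}
\E\log G(z)\le\E\log\Psi+O(ne_m).
\end{equation}

\emph{Step 2: the average over fresh coefficients.} Call an index $0\le i\le n-2$ \emph{isolated} if $b_i=1$ or $b_{i+1}=1$. By (A3), almost surely every isolated $i$ satisfies
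\begin{equation}\label{eqisolated}
\dist(\pi\hat z_i,\pi\hat z_j)\ge R^{-1}n^{-R}-\rho_m\ge2\ell_{m+1}\qquad(0\le j<n,\ j\ne i).
\end{equation}
Redefine $\Psi$ to be $0$ for those values of $(X_m,g')$ that violate \eqref{eqisolated} or the bounds defining $\Omega_R$. Such values have probability zero, so \eqref{eqlower} is unaffected.

Fix any other value of $(X_m,g')$. Let $g''$ have law $\gamma$, and let $u$ be independent of it with law $\gamma_\Pi$. Then $\eta$ and $B\eta+u$ are centered Gaussian vectors. Let $P$ be the orthogonal projection of $(\R^d)^n$ onto the sum of the copies of $V$ at the indices with $b_i=1$. Let $P'$ be the orthogonal projection of $(\R^d)^{n-1}$ onto the sum of the copies of $V$ at the isolated indices.

If $i$ is isolated, then by \eqref{eqisolated} the vector $\xi_{m+1}(\pi\hat z_i)$ is independent of all the other $\xi_{m+1}(\pi\hat z_j)$. Hence
\[
\Cov(\eta)\ge\rho_{m+1}^2P'.
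\]
The coordinate $u_i$ enters only rows $i-1$ and $i$ of $\hat Lu$, and $\hat T'$ preserves $V$. So $\hat LP=P'\hat LP$, which gives $\hat LP\hat L^*\le\|\hat L\|^2P'$. Since $B\hat L=I-\Pi$, we obtain
\[
\Cov(B\eta+u)\ge\frac{\rho_{m+1}^2}{\|\hat L\|^2}(I-\Pi)P(I-\Pi)+\Pi P\Pi\ge\tau^2P
\]
for some $\tau\asymp\rho_{m+1}$. The last inequality uses $\|\hat L\|\lesssim1$ and
\[
|Px|^2\le2|P(I-\Pi)x|^2+2|P\Pi x|^2 .
\]

It follows that $B\eta+u$ has the law of $\tau P\zeta+\zeta'$, where $\zeta$ is a standard Gaussian vector and $\zeta'$ is independent of $\zeta$. Condition on $\zeta'$. The arguments $y_i'$ of the factors of $G$ are then independent. Each is the reduction modulo $\Z^D$ of a Gaussian vector with covariance $\tau^2I$.

An upper Riemann sum of mesh $\rho$ for a one-dimensional Gaussian density of variance $\tau^2$ is at most $1+\rho/\tau$. Since $\Theta$ has average at most $1$ on each cube of level $m+2$, each factor of $G$ has expectation at most $(1+\rho_{m+2}/\tau)^D$. Therefore, for large $m$,
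\[
\int\Psi\,d\gamma(g'')\le(1+\rho_{m+2}/\tau)^{Dn}\le2 .
\]

Lemma \ref{leminfo} now gives $\E\log\Psi\le I_m+\log(2R)$. Combining this with \eqref{eqstationary} and \eqref{eqlower} proves the claim.
\end{subproof}

\subsection{Conclusion of the proof}
For large $m$ put $c_{m+2}=2(I_m/n_m+Ce_m)$, where $C$ is the implied constant in Claim \ref{claimbias}. This sequence is summable by Claim \ref{claimsum}.

If $\Theta$ is a test function of type $(m+2,1)$, then so is $(1+\Theta)/2$, and
\[
\log\Theta\le2\log\frac{1+\Theta}2 .
\]
So Claim \ref{claimbias} proves \eqref{eqbias} when $J=1$.

Finally, let $\Theta$ have type $(m,J)$, and let $\Theta_l$ be its average over the cubes of level $l$. Then $\Theta_m\le1$ and $\Theta_{m+J}=\Theta$, so
\[
\log\Theta\le\sum_{l=m}^{m+J-1}\log\frac{\Theta_{l+1}}{\Theta_l}.
\]
Each ratio $\Theta_{l+1}/\Theta_l$ is a test function of type $(l,1)$, and \eqref{eqbias} follows. This proves Proposition \ref{propbias}, and with it Theorems \ref{thmorbits}, \ref{thmsystem}, \ref{thmobservable} and \ref{thmIFS}.\qed

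\end{document}
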